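\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\renewcommand{\thesubsection}{\arabic{subsection}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Mot}{\mathsf{Mot}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\Loc}{\mathrm{Loc}}
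\newcommand{\DN}{\mathrm{DN}_{\mathrm{gm}}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Be}{\mathrm{B}}
\newcommand{\KS}{\mathrm{KS}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Eq}{\mathrm{Eq}}
\newcommand{\Spec}{\mathrm{Spec}}

\title{Moduli of Nori motives.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that polarised Nori motives with given Hodge numbers, pure or mixed, have a moduli space over $\Q$. With a level structure it is a formally smooth ind-scheme, a countable union of quasi-projective schemes, and its period map is formally étale. The Siegel modular varieties are open and closed in it. As applications, isomorphism of motives in a family is the equivalence relation given by a morphism to a quasi-projective variety, and every Nori motive over $\C$ has a smallest algebraically closed field of definition, whose transcendence degree is the rank of a Kodaira--Spencer map.
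\end{abstract}
\tableofcontents

\subsection{Introduction.}
Let $S$ be a scheme of finite type over $\Q$. The relative Nori motives of Ivorra and Morel \cite{IM}, as developed in \cite{Ter24,Tub23,RT}, give an unconditional meaning to a family of mixed motives parametrised by $S$. Tubach determined the simplest such families in \cite{Tub24}. He showed that relative Artin motives are the same for Nori and for Voevodsky, and that over a connected normal base the dualisable ones in the heart are the Artin representations of the étale fundamental group. One can read this as saying that Artin motives have discrete moduli. In weight one the moduli of abelian varieties take over. Deligne \cite{Del79} hoped that Shimura varieties with rational weight are moduli spaces of motives, and Milne \cite{Mil94} proved this for those of abelian type.

For general Hodge numbers there is no Shimura variety to start from. Quotients of non-classical period domains are not algebraic \cite{GRT}, and Griffiths transversality prevents most of their points from being motivic. We show that the moduli space of motives exists nevertheless, for all Hodge numbers, and that it is algebraic and defined over $\Q$.

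Unless we say otherwise, schemes are separated and of finite type over $\Q$, and $S^\an$ is the analytic space of $S_\C$. A \emph{motivic local system} on $S$ is an object $M$ of the ordinary heart of the category $\DN(S,\Z)$ of integral Nori motives \cite{RT} whose Betti realisation $M_\Be$ is a local system of free $\Z$-modules. We write $\Loc(S)$ for their category. The motive $M_\Q$ has a weight filtration $W$, and $M$ has a de Rham realisation $M_\dR$, which is a vector bundle on $S$ (Section~\ref{sec:real}). We fix Hodge numbers $h=(h^{p,q})$, with $h^{p,q}=h^{q,p}$ and finite sum $r$, and an integer $N\geqslant 3$.

\begin{defi}\label{def:main}
Let $S$ be a scheme.
\begin{enumerate}
\item A \emph{polarised motive} on $S$, of type $h$ and level $N$, is a triple $A=(M,\psi,\eta)$. Here $M\in\Loc(S)$, $\psi$ is a collection of morphisms $\psi_w\colon \Gr^W_wM_\Q\otimes\Gr^W_wM_\Q\to\Q(-w)$, and $\eta$ is an isomorphism $(\Z/N)^r\simeq M/N$. We ask that at each point of $S(\C)$ the Hodge realisation have Hodge numbers $h$ and be graded-polarised by $\psi$. We write $\Mot(S)$ for the set of isomorphism classes, and put $A_\dR=M_\dR$.
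\item A \emph{family of polarised motives} on $S$ is a pair $(A,F)$, where $A\in\Mot(S)$ and $F$ is a filtration of type $h$ on $A_\dR$ (Construction~\ref{con:period}) which equals the Hodge filtration at each point of $S(\C)$. We write $\MM(S)$ for the set of these pairs.
\end{enumerate}
\end{defi}

If $S$ is smooth then $F$ exists and is unique, so $\MM(S)=\Mot(S)$. Motives do not see nilpotents, and on a general base $F$ supplies the infinitesimal information. This imitates the Grothendieck--Messing description of deformations of abelian varieties \cite{Mes}.

Let $\Hc$ be the complex manifold classifying graded-polarised integral mixed Hodge structures of type $h$ and level $N$, and let $d$ be its dimension. A family on $S$ has a period map $S^\an\to\Hc$. Our main result is the following.

\begin{thm}\label{thmA}
The functor $\MM$ is a formally smooth ind-scheme over $\Q$, the union of a sequence of closed immersions of quasi-projective schemes. More precisely, it is the union of subfunctors $\PP_1\subset\PP_2\subset\cdots$ with the following properties.
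\begin{enumerate}
\item Each $\PP_i$ is a Noetherian formal scheme, which is locally the completion of a smooth $\Q$-scheme of dimension $d$ along a closed subscheme. Its reduced subscheme $P_i$ and all the infinitesimal neighbourhoods of $P_i$ in $\PP_i$ are quasi-projective over $\Q$.
\item The scheme $P_i$ is closed in $P_{i+1}$, and $\PP_i$ is the completion of $\PP_{i+1}$ along $P_i$.
\item The period map $P_i^\an\to\Hc$ is finite and unramified. At each complex point, the period map identifies the completed local rings of $\PP_{i,\C}$ and of $\Hc$.
\end{enumerate}
\end{thm}

Part (3) is a local Torelli theorem for motives. An increasing union cannot be avoided, even locally (Remark~\ref{rem:ind}).

Here is what the theorem says about a smooth projective family over a smooth base $S$, with a polarisation and a level structure on its cohomology. There is a morphism from $S$ to a quasi-projective $\Q$-scheme $P$ such that two complex points have the same image exactly when their polarised motives are isomorphic. The period map factors through a finite map $P^\an\to\Hc$ which is locally a closed embedding. So, once some of its sheets are separated, the period image has a canonical model over $\Q$, together with its singularities and its whole formal neighbourhood in $\Hc$.

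Our second result locates the classical moduli spaces inside $\MM$.

\begin{thm}[Theorem~\ref{thm:comp} and Corollary~\ref{cor:ab}]
Suppose that a family on a smooth connected scheme $S$ has a period map of rank $d$ at some point. Then $S$ dominates an open and closed subscheme of $\MM$ which is smooth and quasi-projective, and whose analytification is a finite covering of a union of components of $\Hc$. In particular, the moduli scheme of principally polarised abelian varieties with level $N$ structure is open and closed in the corresponding $\MM$.
\end{thm}

We end with applications to fields of definition (Theorem~\ref{thm:field}) and to the locus where a variation of Hodge structure is motivic (Corollary~\ref{cor:locus}).

The proof rests on the algebraicity and quasi-projectivity of period images over $\C$, due to Bakker, Brunebarbe and Tsimerman \cite{BBT1,BBT2}. They also use flag bundles to algebraise, over $\C$, the infinitesimal neighbourhoods of these images \cite[Proposition 2.9]{BBT2}. Models over number fields of the Stein factorisation of a geometric period map appear in the work of Bakker, Shankar and Tsimerman \cite[\S1.4]{BST}. That variety is normal and depends on the chosen family. On the motivic side we use André's deformation principle \cite{And}, which for Nori motives follows from the theorem of the fixed part (see \cite{Jac}). Proposition~\ref{prop:eq} is close to Terenzi's motivic analogue of the Cattani--Deligne--Kaplan theorem \cite{Ter26}.

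The main observation is that isomorphism of motives is an \emph{open} and closed subrelation of isomorphism of Hodge structures. Its quotient is therefore unramified over the period image. Unramifiedness lets us describe the structure sheaf of the quotient by the Gauss--Manin connection. This gives both the descent to $\Q$ and algebraic charts for $\MM$.

We do not prove that $\MM(\C)\to\Hc$ is injective, which is a form of the Hodge conjecture, and we do not determine its image. No conjecture is used.

\subsection{Motivic local systems and period maps.}\label{sec:real}
We use the following properties of Nori motives with coefficients $\Lambda=\Z$ or $\Q$. They are proved in \cite{IM,Ter24,Tub23} for $\Q$ and in \cite{RT} for $\Z$.
\begin{enumerate}
\item[(N1)] On schemes of finite type over a subfield of $\C$, the categories $\DN(-,\Lambda)$ have the six operations and an ordinary t-structure. The Betti realisation commutes with the operations and is t-exact and conservative, hence faithful on the heart. Over a field $k$ the heart is Nori's category $\mathcal M(k,\Lambda)$. Torsion objects of the heart are constructible étale sheaves.
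\item[(N2)] The functor $\DN(-,\Lambda)$ satisfies h-descent, and sends cofiltered limits of schemes with affine transition maps to colimits (continuity).
\item[(N3)] If $S$ is smooth and $M\in\Loc(S)$, then $M_\Q$ has a weight filtration by rational motivic local systems, and its Hodge realisation is an admissible variation of mixed Hodge structure. This realisation is compatible with weights, pullbacks and tensor products.
\end{enumerate}
By (N2), $\Loc$ is a stack for the h-topology, and $\Loc(S)=\Loc(S_\red)$. Smooth schemes form a basis for this topology, so the weight filtration extends to every $S$.

\begin{lem}[Deformation principle]\label{lem:B}
Let $Z$ be a connected finite type $\C$-scheme, let $M,M'\in\Loc(Z)$, and let $u\colon M_\Be\to M'_\Be$ be a morphism of local systems. If $u$ is induced by a morphism of motives at one point $z\in Z(\C)$, then it is induced by a morphism $M\to M'$.
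\end{lem}
\begin{proof}
Let $L$ be the internal Hom from $M$ to $M'$, and let $\pi\colon Z\to\Spec(\C)$ be the structure map. The Betti realisation of $\HH^0(\pi_*L)$ is the group of global sections of $L_\Be$. As $Z$ is connected, $\HH^0(\pi_*L)\to z^*L$ is a monomorphism. The composite of $u_z\colon\Z\to z^*L$ with the projection to its cokernel has zero Betti realisation, so it is zero. Hence $u_z$ factors through $\HH^0(\pi_*L)$, and adjunction gives the required morphism.
\end{proof}

\begin{lem}\label{lem:ext}
Let $j\colon S\to T$ be a dense open immersion of smooth schemes and let $A\in\Mot(S)$. If the Betti local system of $A$ extends to $T^\an$, then $A$ extends to $T$.
\end{lem}
\begin{proof}
Write $A=(M,\psi,\eta)$. The Betti realisation shows that $\HH^0(j_*M)$ lies in $\Loc(T)$. It also shows that $L\simeq\HH^0(j_*j^*L)$ for every $L$ in the heart on $T$ with locally constant realisation. So $\psi$ and $\eta$ extend. The Hodge--Riemann forms of the extension are continuous, everywhere nondegenerate, and positive on the dense set $S^\an$. They are therefore positive everywhere.
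\end{proof}

\begin{constr}\label{con:period}
Let $V$ be a vector bundle on a scheme or an analytic space $S$, with a filtration $W$ by subbundles and nondegenerate $(-1)^w$-symmetric forms $\psi_w$ on the $\Gr^W_wV$. A decreasing filtration $F$ of $V$ is \emph{of type $h$} if each $\Gr_F^p\Gr^W_wV$ is locally free of rank $h^{p,w-p}$, and $F^p\Gr^W_wV$ is the orthogonal of $F^{w-p+1}\Gr^W_wV$. These filtrations are the sections of a smooth separated morphism $\Fl(V)\to S$. It is an iterated affine bundle over a product of isotropic flag bundles, and has relative dimension $d$.

Let $\Hc$ be the set of isomorphism classes of graded-polarised mixed Hodge structures on a lattice $H$, with Hodge numbers $h$ and a basis of $H/N$. The automorphism group of a graded-polarised integral mixed Hodge structure acts faithfully on the associated graded, so it is finite. As $N\geqslant3$, it acts faithfully on $H/N$. Thus $\Hc$ is a disjoint union of quotients $\Gamma\backslash D$, where $D$ is a mixed period domain, open in $\Fl(H_\C)$, and $\Gamma$ is an arithmetic group acting freely and properly discontinuously (see \cite[\S2]{BBT2}). It is a complex manifold with a universal local system and a universal filtration of type $h$.

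For the same reason, and by faithfulness of the Betti realisation, polarised motives of level $N$ have no nontrivial automorphisms. Hence $\Mot$ is an h-sheaf of sets.

Each $A\in\Mot(S)$ defines a map of sets $\varphi_A\colon S^\an\to\Hc$, which is holomorphic if $S$ is smooth. In general choose a proper surjection $S'\to S$ with $S'$ smooth. Since $S'^{\an}\to S^\an$ is a topological quotient map, $\varphi_A$ is continuous, and the Betti local system of $A$ is the pullback of the universal one.
\end{constr}

We now state the results of \cite{BBT2} that we need, with the numbering of the arXiv version.

\begin{thm}[Bakker -- Brunebarbe -- Tsimerman]\label{thm:BBT}
Let $X$ be a separated finite type $\C$-scheme.
\begin{enumerate}
\item (Proposition 2.6 and definable GAGA.) If $L$ is a local system on $X^\an$ with quasi-unipotent local monodromy, then $L\otimes\Oc_{X^\an}$ has a canonical algebraic structure, functorial in $L$ and $X$. For $X$ smooth it is Deligne's structure with regular singularities.
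\item (Theorem 1.1 and Corollary 2.7.) Let $\varphi\colon X^\an\to\Hc$ be a holomorphic map whose filtration is algebraic and which defines an admissible variation on $X_\red$. Then $\varphi$ is the composite of a schematically dominant algebraic morphism $X\to Y$, with $Y$ quasi-projective, and a closed immersion $Y^\an\to\Hc$.
\item (Lemma 2.3.) Suppose moreover that $X$ is the complement of a normal crossing divisor in a smooth proper variety. If at each boundary point no nontrivial nonnegative combination of the local monodromy logarithms is zero, then $\varphi$ is proper.
\end{enumerate}
\end{thm}

\begin{prop}[De Rham realisation]\label{prop:dR}
For every scheme $S$ there is an exact tensor functor $M\mapsto M_\dR$ from rational motivic local systems to vector bundles on $S$, compatible with pullbacks. There is a compatible isomorphism of $M_{\dR,\C}$ with the canonical algebraisation of $M_\Be\otimes\Oc_{S^\an}$. If $S$ is smooth, the connection and the Hodge filtration are defined on $M_\dR$.
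\end{prop}
\begin{proof}
First let $S$ be smooth of dimension $n$. The question is local, so we may take $S$ quasi-projective. Étale motives have a de Rham realisation in regular holonomic $\mathcal D$-modules over $\Q$. It commutes with the six operations and corresponds to the Betti realisation under the Riemann--Hilbert correspondence. Both facts come from the universal property of \cite{DG}; see also \cite{Dre}.

Consider the abelian category of triples formed by a regular holonomic $\mathcal D_S$-module, a rational perverse sheaf on $S^\an$, and a Riemann--Hilbert isomorphism between their complexifications. Its forgetful functor to perverse sheaves is faithful and exact. The universal property defining perverse Nori motives \cite{IM} therefore lifts the Betti realisation to an exact functor $\dR$ with values in these triples. It commutes with shifted smooth pullbacks, pushforwards along closed immersions and external products, because these t-exact operations are defined on Nori motives through the same universal property \cite{IM,Ter24}. For a motivic local system $M$, the $\mathcal D$-module $\dR(M[n])$ is a vector bundle with connection, as one sees over $\C$. We call it $M_\dR$.

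Compatibility with a pullback means that a given isomorphism over $\C$ is defined over $\Q$. Locally, a morphism of smooth schemes is a composite of inclusions of smooth divisors and a smooth projection. So let $i\colon Z\to S$ be a smooth divisor, with complement $j$. We have an exact sequence of perverse motives
\[0\to i_*i^*M[n-1]\to j_!j^*M[n]\to M[n]\to0.\]
The adjunction map $j_!j^*\dR(M[n])\to\dR(j_!j^*M[n])$ is an isomorphism, since it is one over $\C$. Taking kernels gives the compatibility with $i^*$. Tensor products are obtained from external products by restriction to the diagonal.

Over a number field we have constructed the usual de Rham realisation, on which the Hodge filtration is defined \cite{HMS}. So the Hodge filtration of $M_{\dR,\C}$ and its conjugates under $\Aut(\C)$ agree at all algebraic points. They are therefore equal, and the filtration descends to $\Q$.

For general $S$, recall that a crystal in vector bundles on $S$ is a compatible system of vector bundles on all schemes $T$ equipped with a map $T_\red\to S$. On a smooth scheme this is a vector bundle with integrable connection. Quasi-coherent crystals satisfy h-descent \cite[\S3.2]{GR}. So do crystals in vector bundles, which are the dualisable crystals whose fibres lie in degree zero. Our functor thus extends from smooth schemes to a functor from motivic local systems to crystals in vector bundles on any $S$. We let $M_\dR$ be its value on $S$. By Theorem~\ref{thm:BBT}(1), $M_\Be$ also defines a crystal on $S_\C$, and the comparison isomorphism extends by h-descent.
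\end{proof}

This completes Definition~\ref{def:main}. The functor $\MM$ is a Zariski sheaf. A family $(A,F)$ on $S$ defines a holomorphic map $\varphi_{A,F}\colon S^\an\to\Hc$ whose underlying continuous map is $\varphi_A$.

\subsection{The locus where two motives agree.}

\begin{prop}\label{prop:eq}
Let $S$ be a scheme and let $A,B\in\Mot(S)$. There is a reduced closed subscheme $\Eq(A,B)$ of $S$ with the following properties.
\begin{enumerate}
\item Its complex points are the $s\in S(\C)$ with $A_s\simeq B_s$.
\item A morphism $g\colon S'\to S$ satisfies $g^*A=g^*B$ if and only if its image lies in $\Eq(A,B)$.
\item The set $Z=\{s\mid\varphi_A(s)=\varphi_B(s)\}$ is Zariski closed in $S(\C)$, and $\Eq(A,B)(\C)$ is a union of connected components of $Z$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose a proper surjection $\widetilde S\to S$ with $\widetilde S$ smooth. Apply Theorem~\ref{thm:BBT}(2) to $\widetilde S_\C\sqcup\widetilde S_\C$, with $A$ on the first copy and $B$ on the second. The preimage of $Z$ in $\widetilde S(\C)$ is then the equaliser of two algebraic maps to a quasi-projective scheme. So $Z$ is Zariski closed, and we give it its reduced structure.

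On $Z^\an$, the Betti local systems of $A$ and $B$ are pullbacks of the universal one along the same map. This gives an isomorphism $u$ between them. At each point, $u$ is the only isomorphism of Hodge structures that respects the polarisations and the level structures.

Let $E\subset Z$ be the set of points with $A_s\simeq B_s$. At such a point $u$ is motivic. By Lemma~\ref{lem:B}, $u$ is induced by a morphism of motives on every connected component of $Z$ that meets $E$. By (N1) this morphism is an isomorphism of polarised motives. Hence $E$ is a union of connected components of $Z$, and $A\simeq B$ over $E$.

For $\tau\in\Aut(\C)$, the fibre of $A$ at the conjugate point $\tau s$ is the base change of $A_s$ along $\tau$, and the same holds for $B$. So the closed set $E$ is stable under $\Aut(\C)$. It is therefore the set of complex points of a reduced closed subscheme $\Eq(A,B)$ of $S$. This proves (1) and (3).

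By continuity, the isomorphism over $\Eq(A,B)_\C$ is defined over $\Eq(A,B)\times\Spec(R)$ for a finitely generated $\Q$-algebra $R\subset\C$. This scheme is an h-cover of $\Eq(A,B)$. As $\Mot$ is an h-sheaf of sets, $A=B$ on $\Eq(A,B)$. Now (2) follows from (1) and the equality $\Mot(S')=\Mot(S'_\red)$.
\end{proof}

\subsection{Proper families and their quotients.}
We first enlarge a family so that its period map becomes proper. The argument is that of \cite[Proposition 2.4]{BBT2}, carried out over $\Q$.

\begin{lem}\label{lem:proper}
Let $S$ be smooth and let $A\in\Mot(S)$. There are a dense open immersion of $S$ in a smooth scheme $T$ and an extension $B\in\Mot(T)$ of $A$ such that $\varphi_B$ is proper.
\end{lem}
\begin{proof}
Choose a smooth compactification $\overline S$ whose boundary is a normal crossing divisor with smooth components $D_i$, $i\in I$. The local monodromies are quasi-unipotent and trivial modulo $N$, so they are unipotent. For $x\in\overline S^\an$ let $I(x)$ be the set of $i$ with $x\in D_i^\an$, and let $N_i$, $i\in I(x)$, be the monodromy logarithms at $x$. Put
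\[K_x=\Big\{a\in\R^{I(x)}\ \Big|\ \sum a_iN_i=0\Big\}\subset\R^I.\]
These subspaces are rational and finite in number. Subdivide the orthant $\R^I_{\geqslant0}$ by finitely many rational hyperplanes which cut out all of them, and refine the result to a smooth fan. Each cone of this fan meets each $K_x$ in a face.

The fan defines a toroidal modification $\overline S'\to\overline S$ over $\Q$, which is an isomorphism over $S$. Above $x$, the divisor attached to a ray with primitive vector $a$ has monodromy logarithm $\sum a_iN_i$. The vanishing of this logarithm can be read on the étale sheaves $M/n$, where $M$ is the motive of $A$ and $n\geqslant1$. It therefore holds for all or for none of the geometric components of an irreducible boundary divisor of $\overline S'$.

Let $T$ be the complement in $\overline S'$ of the boundary divisors with nontrivial monodromy. The local system extends to $T^\an$, so $A$ extends by Lemma~\ref{lem:ext}. At a point of $\overline S'^{\an}$, the nonnegative relations among the monodromy logarithms form a face of the corresponding cone. This face is spanned by rays whose logarithm is zero. So there is no nontrivial nonnegative relation among the divisors that we removed, and Theorem~\ref{thm:BBT}(3) applies.
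\end{proof}

For the rest of this section, $T$ is smooth and $B\in\Mot(T)$ has a proper period map. We put $R=\Eq(p_1^*B,p_2^*B)\subset T\times T$. Its complex points form an equivalence relation on $T(\C)$.

\begin{prop}\label{prop:quot}
There are a reduced quasi-projective $\C$-scheme $X$, a proper surjection $q\colon T_\C\to X$ whose fibres on complex points are the classes of $R$, and a finite unramified holomorphic map $\iota\colon X^\an\to\Hc$ with $\iota\circ q=\varphi_B$.
\end{prop}
\begin{proof}
Let $f\colon T_\C\to Y$ be given by Theorem~\ref{thm:BBT}(2). It is proper because $\varphi_B$ is. By Proposition~\ref{prop:eq}(3), $R_\C$ is an open and closed subset of $T_\C\times_YT_\C$.

Let $y\in Y(\C)$. The classes of $R$ in $f^{-1}(y)$ are open and closed, so there are finitely many of them, say $C_1,\dots,C_m$. As $f$ is proper, there is an étale neighbourhood $U$ of $y$ over which this partition extends to a decomposition $T_U=T_1\sqcup\dots\sqcup T_m$, where $T_U=T_\C\times_YU$. The pullback of $R_\C$ and $\bigsqcup_iT_i\times_UT_i$ are open and closed subsets of the proper $U$-scheme $T_U\times_UT_U$, and they agree above $y$. After shrinking $U$ they are equal.

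Let $e_i$ be the idempotent of $T_i$, and put
\[\mathcal A_U=\bigoplus_i\Oc_U\,e_i\subset f_*\Oc_{T_U}.\]
The spectrum of $\mathcal A_U$ is the disjoint union of the reduced closed subschemes $f(T_i)$ of $U$. It is finite and unramified over $U$. The map from $T_U$ to it is surjective, and its fibres are the classes of $R$.

Every open and closed subset of $T_U$ which is a union of classes comes from $\Spec(\mathcal A_U)$, so its idempotent lies in $\mathcal A_U$. This remains true after étale base change. It follows that the algebras attached to two such neighbourhoods agree on their overlap. They descend to a coherent subalgebra $\mathcal A\subset f_*\Oc_{T_\C}$. We take $X=\Spec(\mathcal A)$, which is quasi-projective because it is finite over $Y$.
\end{proof}

\begin{prop}\label{prop:desc}
The morphism $q$ descends to a morphism $q\colon T\to P$ over $\Q$, with $P$ reduced and quasi-projective. There is a family $(A,F)\in\MM(P)$ such that $q^*A=B$ and $\varphi_{A,F}=\iota$. Distinct complex points of $P$ have non-isomorphic polarised motives.
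\end{prop}
\begin{proof}
The space $X$ has the quotient topology, and $\Oc_X$ is a subsheaf of the coherent sheaf $\mathcal Q=q_*\Oc_{T_\C}$. As $R$ is defined over $\Q$, the group $\Aut(\C)$ acts on the ringed space $(X,\mathcal Q)$. We claim that it preserves $\Oc_X$.

Let $x\in X(\C)$ and $y=\iota(x)$. By faithful flatness, a germ $g\in\mathcal Q_x$ lies in $\Oc_{X,x}$ if and only if its image in $\widehat{\mathcal Q}_x$ lies in $\widehat\Oc_{X,x}$. The latter ring is a quotient of $\widehat\Oc_{\Hc,y}$, because $\iota$ is unramified. By the theorem on formal functions, $\widehat{\mathcal Q}_x$ injects into the product of the $\widehat\Oc_{T_\C,t}$ over the complex points $t$ of $q^{-1}(x)$. Hence
\begin{equation}\label{eq:crit}
g\in\Oc_{X,x}\iff\text{some } u\in\widehat\Oc_{\Hc,y}\text{ satisfies } g=\varphi_B^*u \text{ in }\widehat\Oc_{T_\C,t}\text{ for all }t\in q^{-1}(x)(\C).
\end{equation}

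The right-hand side can be expressed algebraically. Put $V=B_\dR$, with its Hodge filtration $F$. For each $t$, the comparison isomorphism identifies the formal neighbourhood of $y$ in $\Hc$ with that of $F_t$ in $\Fl(V_t)$. In these terms, the formal period map at $t$ is obtained by trivialising $V$ with its connection and reading off $F$. The identifications attached to two points $t,t'$ differ by the fibre at $(t,t')$ of the isomorphism $p_1^*V\simeq p_2^*V$ on $R$, which comes from $p_1^*B=p_2^*B$. The bundle $V$, its connection, its filtrations, its forms and this isomorphism are all defined over $\Q$. So \eqref{eq:crit} is invariant under $\Aut(\C)$, which proves the claim.

We obtain a descent datum on $X$ relative to $\C/\Q$, compatible with $q$. The morphism $q$ has a model $T_L\to X_L$ over a finitely generated subfield $L$ of $\C$. For $\tau\in\Aut(\C/L)$, the descent datum and the action given by this model are both compatible with $q$, so they agree. By Weil's theorem, in the form of \cite[Theorem 1.1]{Mil99}, a descent datum on a reduced quasi-projective $\C$-scheme that is split over a finitely generated field is effective. This gives $P$, and $q$ descends because it is equivariant. Quasi-projectivity descends along field extensions.

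The map $q$ is an h-cover and $(T\times_PT)_\red=R$. So $B$ descends to some $A\in\Mot(P)$, and $\varphi_A=\iota$ on points. The last assertion follows from the definition of $R$.

It remains to construct $F$ on $P$. The map $\iota$ defines a holomorphic section $\sigma$ of $\Fl(A_\dR)\to P$. The Hodge filtration on $T$ is a proper $\Q$-morphism $T\to\Fl(A_\dR)$. Its reduced image $\Sigma$ has the image of $\sigma$ as analytification. Thus $\Sigma\to P$ is an isomorphism analytically, hence algebraically, and its inverse is the required filtration.
\end{proof}

\subsection{The representability theorem.}
We keep $T$, $B$, $P$ and $(A,F)$ as above. Let $\PP\subset\MM$ be the subfunctor of families all of whose complex fibres are isomorphic to fibres of $A$.

\begin{lem}\label{lem:red}
If $S$ is reduced, then $g\mapsto g^*(A,F)$ is a bijection $P(S)\to\PP(S)$.
\end{lem}
\begin{proof}
Injectivity follows from the last assertion of Proposition~\ref{prop:desc}. Let $(A',F')\in\PP(S)$, and let $Z=\Eq(p_1^*A',p_2^*A)\subset S\times P$. The projection $Z\to S$ is bijective on complex points. The space $Z^\an$ is closed in $S^\an\times_\Hc P^\an$, which is proper over $S^\an$ because $\iota$ is finite. So $Z^\an$ is the graph of a continuous map $g\colon S^\an\to P^\an$.

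We have $\iota\circ g=\varphi_{A',F'}$ on points. Since $\iota$ is locally a closed embedding and $S^\an$ is reduced, $g$ is holomorphic. Hence $Z\to S$ is an isomorphism, and $g$ is a morphism over $\Q$. Proposition~\ref{prop:eq}(2) gives $g^*A=A'$. The filtrations $g^*F$ and $F'$ agree at all complex points of the reduced scheme $S$, so they are equal.
\end{proof}

\begin{prop}\label{prop:chart}
The functor $\PP$ is a Noetherian formal scheme with reduced subscheme $P$. It is locally the completion of a smooth scheme of dimension $d$ along a closed subscheme. At each complex point, the period map identifies the completed local rings of $\PP_\C$ and $\Hc$.
\end{prop}
\begin{proof}
For $U\subset P$ open, let $\PP_U(S)$ be the set of elements of $\PP(S)$ whose restriction to $S_\red$ lies in $U(S_\red)$. By Lemma~\ref{lem:red} this is an open subfunctor of $\PP$. It is enough to describe $\PP_U$ for a small affine neighbourhood $U$ of each closed point $p$. Let $\mathcal T$ be the pullback, along the section $F$, of the relative tangent bundle of $\Fl(A_\dR)\to P$. It is a vector bundle of rank $d$.

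Let $U\subset Z$ be a closed embedding in a smooth affine scheme, with ideal $\mathcal I$ and completion $\widehat Z$. The polarised motive $A$ extends uniquely to each infinitesimal neighbourhood of $U$. Its de Rham crystal gives a vector bundle with integrable connection on $\widehat Z$. As $\Fl$ is smooth and $U$ is affine, $F$ extends to a filtration $\widehat F$ of type $h$ on this bundle. This defines a morphism
\[c\colon\widehat Z\to\PP_U.\]
Differentiating $\widehat F$ with the connection gives a map of vector bundles $\KS\colon T_Z|_U\to\mathcal T|_U$. On the Zariski tangent space $T_pU$ it is, after extension of scalars to $\C$, the differential of $\iota$. So it is injective there.

We can choose $Z$ and $\widehat F$ so that $\KS$ is an isomorphism. After shrinking $U$, embed it in a smooth affine $Z_0$ with $T_pZ_0=T_pU$. Put $m=d-\dim T_pU$ and $Z=Z_0\times\mathbb A^m$, with $U\subset Z_0\times\{0\}$. The first-order extensions of $F$ form a torsor under $\mathrm{Hom}(\mathcal I/\mathcal I^2,\mathcal T|_U)$. The coordinates $x_1,\dots,x_m$ of $\mathbb A^m$ generate a free direct summand of $\mathcal I/\mathcal I^2$. We may therefore prescribe the vectors $\KS_p(\partial/\partial x_j)$ freely, without changing $\KS_p$ on $T_pU$. Choose them to span a complement of $\KS_p(T_pU)$, and then extend the filtration to all orders. Now $\KS$ is an isomorphism at $p$, and hence everywhere after shrinking $Z$.

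We claim that $c$ is then an isomorphism. It is bijective on reduced schemes by Lemma~\ref{lem:red}. We may work with affine $S$ and use induction on the order of nilpotence of its nilradical. So let $S_0\subset S$ be a nilpotent thickening whose ideal $J$ is killed by the nilradical. Let $z_0\in\widehat Z(S_0)$, and let $g\colon S_\red\to U$ be its restriction.

The lifts of $z_0$ to $S$ form a torsor under $\Gamma(g^*T_Z\otimes J)$, since $Z$ is smooth. A lift of $c(z_0)$ to $S$ is an extension of a filtration from $S_0$ to $S$ on a fixed vector bundle, because $\Mot(S)=\Mot(S_0)$. These lifts form a torsor under $\Gamma(g^*\mathcal T\otimes J)$. The connection is the first-order part of the crystal structure, so two lifts of $z_0$ which differ by $\delta$ give filtrations which differ by $\KS(\delta)$. Thus $c$ is a bijection between the two torsors, and the claim follows.

Finally, at a complex point of $U$ the period map is a morphism between smooth formal germs of dimension $d$. Its differential is $\KS$, so it is an isomorphism.
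\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Each pair $(T,B)$ with $T$ smooth and $\varphi_B$ proper gives a subfunctor $\PP$ of $\MM$. These subfunctors form a directed system, since we can take disjoint unions of pairs. They exhaust $\MM$: given a family on $S$, apply Lemma~\ref{lem:proper} to the disjoint union of the strata of a smooth stratification of $S_\red$.

There are only countably many pairs up to isomorphism. Indeed there are countably many $T$. By continuity and Proposition~\ref{prop:eq}, $B$ is determined by its restrictions to the generic points of $T$. Nori's category over a finitely generated field is the category attached to a countable diagram, so it has countably many isomorphism classes and countable Hom groups. We can thus choose a cofinal increasing sequence $\PP_i$.

Propositions~\ref{prop:quot}, \ref{prop:desc} and \ref{prop:chart} give (3), and also (1) except for the quasi-projectivity of the $n$-th infinitesimal neighbourhood $P_i^{(n)}$. This scheme carries a family, so it has a period map with algebraic filtration. The variation on $P_i$ is admissible, because admissibility is tested on punctured discs and these lift to $T$ after a finite cover. By Theorem~\ref{thm:BBT}(2), $P^{(n)}_{i,\C}$ maps algebraically to a quasi-projective scheme. This map is finite since $\iota$ is. Hence $P_i^{(n)}$ is quasi-projective.

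By Lemma~\ref{lem:red} we have a morphism $P_i\to P_{i+1}$, compatible with the period maps. It is therefore finite and unramified. It is also injective on complex points, so it is a closed immersion. By definition, $\PP_i$ consists of the points of $\PP_{i+1}$ that are set-theoretically supported on $P_i$. This proves (2).

It follows that $\MM$ is the union of the closed immersions $P_i^{(i)}\subset P_{i+1}^{(i+1)}$. It is formally smooth because each $\PP_i$ is.
\end{proof}

\begin{cor}
The stack of families of polarised motives of type $h$, without level structure, is an increasing union of separated Deligne--Mumford stacks of finite type over $\Q$ with quasi-projective coarse spaces.
\end{cor}
\begin{proof}
Level structures form a finite étale torsor under $G=\mathrm{GL}_r(\Z/N)$, so the stack is $[\MM/G]$. Replacing each pair $(T,B)$ by the disjoint union of its translates, we may assume that the $\PP_i$ are stable under $G$. The stacks $[P_i^{(i)}/G]$ then have the required properties.
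\end{proof}

\subsection{Components and fields of definition.}

\begin{thm}\label{thm:comp}
Let $S$ be smooth and connected, and let $A\in\Mot(S)$ have a period map of rank $d$ at some point. Then $S\to\MM$ factors through a dominant morphism to a smooth quasi-projective scheme $P$ which is open and closed in $\MM$. The period map makes $P^\an$ a finite covering of a union of connected components of $\Hc$.
\end{thm}
\begin{proof}
Take $T\supset S$ as in Lemma~\ref{lem:proper}, and let $P$ and $\PP$ be attached to it. The scheme $P$ is irreducible of dimension $d$. In a chart $U\subset Z$ from Proposition~\ref{prop:chart}, $U$ is therefore a union of connected components of $Z$. So $P$ is smooth and $\PP=P$. The period map is finite and, by the same proposition, étale.

If $\PP_i$ contains $P$, then the completion of $\PP_i$ along $P$ is $P$ itself. The ideal of $P$ thus equals its square, and it vanishes near $P$ by Nakayama's lemma. Hence $P$ is open and closed in every such $\PP_i$.
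\end{proof}

\begin{cor}\label{cor:ab}
Let $h^{1,0}=h^{0,1}=g$ be the only nonzero Hodge numbers. Let $\mathcal A_{g,N}$ be the moduli scheme over $\Q$ of principally polarised abelian varieties with a basis of $\HH^1$ modulo $N$. Then $\HH^1$ identifies $\mathcal A_{g,N}$ with an open and closed subscheme of $\MM$.

In particular, let $S$ be any connected scheme, possibly singular or non-reduced. A family of polarised motives on $S$ with one complex fibre in $\mathcal A_{g,N}$ comes from a unique principally polarised abelian scheme with level structure.
\end{cor}
\begin{proof}
The first cohomology of the universal abelian scheme, with its unimodular Riemann form, is a polarised motive on the smooth scheme $\mathcal A_{g,N}$. By Riemann's theorem its period map is an isomorphism onto a union of components of $\Hc$. So we may take for $T$ each connected component of $\mathcal A_{g,N}$ in the proof of Theorem~\ref{thm:comp}. Then $q\colon T\to P$ is étale and bijective, hence an isomorphism. Distinct components have disjoint images because the period map is injective.
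\end{proof}

When $h^{0,0}$ is the only nonzero Hodge number we have $d=0$, and $\MM$ is a disjoint union of spectra of number fields. Such motives therefore become constant on a finite étale cover of the base. For Artin motives over a normal base this agrees with the description in \cite{Tub24}.

We turn to fields of definition. For a field $K$ of characteristic zero, $\MM(K)$ is the colimit of the $\MM(\Spec(R))$ over the finitely generated $\Q$-algebras $R\subset K$. The smooth ones are cofinal, so $\MM(K)$ is the set of isomorphism classes of polarised motives over $K$ with level structure. Here a polarisation is a collection of forms that descends to a finitely generated subfield and is a graded polarisation at every complex embedding of that subfield.

Every rational Nori motive has a lattice and such a polarisation. Indeed, a pure Nori motive is an André motive \cite[\S10.2]{HMS}, hence a direct summand of a sum of motives $\HH^n(X)(m)$ with $X$ smooth and projective. The form given by the Lefschetz decomposition polarises it at every embedding. So over an algebraically closed field every Nori motive underlies a point of $\MM$, for its Hodge numbers.

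\begin{thm}\label{thm:field}
\begin{enumerate}
\item Let $K$ be a field of characteristic zero and let $x\in\MM(K)$. There is a finitely generated subfield $\kappa(x)$ of $K$ such that $x$ descends to a subfield $K_0$ if and only if $\kappa(x)\subset K_0$. The descent is unique.
\item Every $M\in\mathcal M(\C,\Q)$ has a smallest algebraically closed field of definition $K_M\subset\C$.
\item Write $M$ as the fibre of a rational motivic local system on a smooth connected scheme $S$, at a complex point $s$ above the generic point. Then the transcendence degree of $K_M$ over $\Q$ is the rank of the Kodaira--Spencer map $T_sS_\C\to\mathrm{End}(M_\dR)/F^0$.
\end{enumerate}
\end{thm}
\begin{proof}
For (1), $x$ is a $K$-point of some $P_i$, and we let $\kappa(x)$ be the residue field of its image. This does not depend on $i$, since the transition maps are closed immersions.

For (2), choose a point $x\in\MM(\C)$ with rational motive $M$. It suffices to show that if $M$ descends to a motive $M_0$ over an algebraically closed field $K_0\subset\C$, then so does $x$. The field $K_M$ is then the algebraic closure of $\kappa(x)$.

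Base change from $K_0$ to $\C$ is fully faithful. Indeed, a morphism between two constant motives spreads out to a connected $K_0$-variety, and its fibre at a $K_0$-point has the same Betti realisation. So the polarisation descends. After rescaling, the lattice of $x$ lies between $\Lambda$ and $n\Lambda$ for a lattice $\Lambda$ of $M_0$ and some $n\geqslant1$. It is determined by a subgroup of the finite étale group scheme $\Lambda/n$, so it descends. The level structure descends for the same reason.

For (3), replace $S$ by a connected étale neighbourhood of $s$ on which there are a lattice, a polarisation and a level structure. We get a morphism $g\colon S\to P_i$, and $K_M$ is the algebraic closure of the residue field at the image of the generic point. By generic smoothness, its transcendence degree is the rank of $dg$ at $s$. Since $P_i^\an\to\Hc$ is unramified, this is the rank of the differential of the period map, which is the Kodaira--Spencer map.
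\end{proof}

The next statement concerns variations that are not assumed to come from geometry, such as those on exceptional Shimura varieties.

\begin{cor}\label{cor:locus}
Let $X$ be a smooth connected complex variety and let $\varphi\colon X^\an\to\Hc$ be the period map of an admissible variation. The points whose image under $\varphi$ comes from $\MM(\C)$ form a countable union of closed algebraic subsets of $X$. Either each of these subsets is proper, or the variation is the Hodge realisation of a motivic local system on a finite étale cover of $X$.
\end{cor}
\begin{proof}
By Theorem~\ref{thm:BBT}(2), applied to $X\sqcup P_{i,\C}$, the fibre product $X_i=X\times_\Hc P_{i,\C}$ is algebraic. It is finite and unramified over $X$, and the set in question is the union of the images of the $X_i$. Suppose that some $X_i\to X$ is surjective. Then a reduced irreducible component of $X_i$ is finite, unramified and dominant over the normal variety $X$, hence étale \cite[Exposé I, \S9]{SGA1}. The universal motive on $P_i$ pulls back to it.
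\end{proof}

\begin{rem}\label{rem:ind}
In general $\MM$ is not a Noetherian formal scheme near a given point. Take $h^{2,0}=h^{0,2}=2$ and $h^{1,1}=1$, so that $d=3$. Horizontal tangent vectors are linear maps $H^{2,0}\to H^{1,1}$, and two of them commute only if they are proportional. So every $P_i$ has dimension at most one.

Let $E_0$ be a CM elliptic curve over $\overline\Q$, and write $\mathrm{Sym}^2\HH^1(E_0)=M_0\oplus\Q(-1)$. On a modular curve consider the family $\mathrm{Sym}^2\HH^1(E)\oplus M_0$. The group $\mathrm{SO}_2(\Q)$ acts by isometries on its fibre $(M_0\otimes\Q^2)\oplus\Q(-1)$ at $E_0$. Fix a lattice and a level structure on this fibre, giving a point $x\in\MM(\overline\Q)$.

For $\gamma\in\mathrm{SO}_2(\Q)$, the translates by $\gamma^{-1}$ of the lattice and the level structure extend over a finite étale cover of the modular curve. This gives an immersed curve in $\MM$ through $x$. The kernel of its tangent vector is the image under $\gamma$ of the second copy of $M_0^{2,0}$. We obtain infinitely many tangent directions, so no single $P_i$ contains all these branches.
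\end{rem}

\end{document}
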